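\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\rd}[2]{\lfloor #1\rfloor_{#2}}

\title{Testing Forbidden Order Patterns:\\ A Universal Exponent and a Superlogarithmic Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The ordered removal lemma shows that hereditary properties of ordered graphs and images over a fixed alphabet are testable with a constant number of queries. For real-valued data, the basic hereditary property is that a sequence $f\colon[n]\to\mathbb R$ avoids a given order pattern $\pi$. The best known bounds on its query complexity, for a general pattern, were $\Omega(\log n)$ and $n^{o(1)}$.

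We show that there is an absolute constant $C$ such that for every pattern $\pi$, being $\pi$-free is testable, with two-sided error, using $O_\pi((\eps^{-1}\log n)^C)$ adaptive queries. This gives the polylogarithmic bound conjectured by Newman, Rabinovich, Rajendraprasad and Sohler and by Newman and Varma, with an exponent that does not depend on the pattern.

We also show that the exponent cannot be $1$. While monotone patterns are testable with $O(\log n)$ queries, almost every long pattern requires $(\log n)^{1.05}$ queries, even with adaptivity and two-sided error. This is the first adaptive lower bound for the problem that exceeds the one for monotonicity.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Time series, images and growing networks all come with an order. Which of their properties can be checked by reading a small part of the data, and how small can that part be?

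Over a fixed finite alphabet there is a general answer. Alon, Ben-Eliezer and Fischer~\cite{ABF} proved that every hereditary property of ordered graphs and matrices is testable with a constant number of queries. Ben-Eliezer, Fischer, Levi and Yoshida~\cite{BFLY} explained this through a compact space of limit objects, in which a single finite resolution suffices to approximate any given object. When the entries are real numbers, a single resolution no longer suffices. Already for monotonicity, violations may occur at any of $\log n$ scales, and the query complexity is $\Theta(\log n)$~\cite{EKKRV,Fis}.

The basic hereditary properties in this setting were introduced by Newman, Rabinovich, Rajendraprasad and Sohler~\cite{NRRS}. A \emph{copy} of a permutation $\pi\in S_k$ in $f\colon[n]\to\mathbb R$ is a tuple $i_1<\dots<i_k$ such that $f(i_a)<f(i_b)$ whenever $\pi(a)<\pi(b)$. The sequence is \emph{$\pi$-free} if it has no copy. It is \emph{$\eps$-far} from being $\pi$-free if at least $\eps n$ values must be changed to make it so. An \emph{$\eps$-tester} queries $f$ adaptively. It must accept $\pi$-free sequences and reject $\eps$-far ones, each with probability at least $2/3$.

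For fixed $\eps$, polylogarithmic testers were known for patterns of length three and for monotone patterns~\cite{NRRS}. For the latter, Ben-Eliezer, Letzter and Waingarten~\cite{BLW} obtained the optimal bound $O(\log n)$. For general patterns, the best bound was $n^{O(1/\log\log\log n)}$, due to Newman and Varma~\cite{NV}. Both \cite{NRRS} and \cite{NV} conjecture a polylogarithmic bound for every pattern, and \cite{NV} raises the problem of proving any adaptive lower bound better than $\Omega(\log n)$.

In this work we address both problems. A single power of $\log n$ suffices for all patterns, and this power must be larger than one.

\subsection{Main ingredients}

Consider a sequence made of two increasing halves whose values interleave, and swap many adjacent pairs in the left half. A swapped pair is easy to find. To complete it to a copy of $(1,3,2)$, we must locate an entry of the right half whose value lies between the two, and binary search does this. Two difficulties appear for longer patterns. The sequence need not be close to monotone, so it is unclear how to search by value. In addition, the parts of a copy separate from each other at up to $k-1$ different scales, and trying all scales for each separation makes the exponent grow with $k$. The following ideas deal with these difficulties.

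\begin{description}
\item[A hierarchy with local access] We cover almost all of the graph of a pattern-free sequence by nested grids, in which every row and column contains few boxes. Any row or column can be computed with few queries.

\item[Sharing work between scales] Before searching a window of scales, we check that the parts of the pattern which outlive the window can be found at all. Along any chain of nested boxes, a given part stops being present at most once. Hence few of the checks that fail can lead to the same place.

\item[Accepting by refutation] We bound the cost of the search only when the input is $\pi$-free. The tester accepts if the search is refuted quickly, and rejects otherwise.
\end{description}

For the lower bound, a copy consists of two pieces with nearly equal values, one in each half of the sequence. We repeatedly move short intervals of positions to other values. A tester that follows two pieces through the scales occasionally sees them separate, and cannot afford to determine whether a moved interval is responsible. Behind this noise we hide a slight bias, which determines where the copies are.

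\subsection{Main results}

\begin{theorem}\label{thm:upper}
There is an absolute constant $C$ such that for every $\pi\in S_k$ and $\eps\in(0,1)$, being $\pi$-free has an $\eps$-tester making $O_k\big((\eps^{-1}\log n)^C\big)$ queries.
\end{theorem}

\begin{corollary}\label{cor:family}
For every finite family $\calF$ of patterns, avoiding all members of $\calF$ has an $\eps$-tester making $O_{\calF}\big((\eps^{-1}\log n)^C\big)$ queries.
\end{corollary}

The second result shows that the bound of~\cite{BLW} does not extend to general patterns.

\begin{theorem}\label{thm:lower}
For all but an $O(1/k)$ fraction of the patterns $\pi\in S_k$, and all sufficiently large $n$, every $\frac1{4k}$-tester for being $\pi$-free makes at least $(\log n)^{1.05}$ queries.
\end{theorem}

Definition~\ref{def:rich} gives an explicit sufficient condition on $\pi$. We have not optimized either exponent, and the exact worst-case exponent remains open. Our tester has two-sided error, and we do not know whether Theorem~\ref{thm:upper} holds with one-sided error.

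\subsection{Related work}

Non-adaptive testers with one-sided error behave differently. They need $\Theta((\log n)^{\lfloor\log_2k\rfloor})$ queries for monotone patterns~\cite{BCLW}, and $\Theta(n^{1-1/(k-1)})$ for the hardest patterns~\cite{BC}. On two-dimensional domains, even adaptive one-sided testers need polynomially many queries for $(1,3,2)$~\cite{CNPV}.

Our upper bound uses several earlier ideas. Newman and Varma~\cite{NV} approximate the graph of $f$ by a sampled grid, apply the Marcus--Tardos theorem to it, and split copies into connected components. Nested decompositions of bounded degree, and dynamic programming over their connected tuples, are due to Guillemot and Marx~\cite{GM}, whose algorithm reads the whole input. Merging many parts in parallel appears in~\cite{BGKTW}. That a larger scale can stand in for a smaller one is central in~\cite{BLW}. Our way of finding a refutation is the classical bound on decision tree depth by the product of the two certificate complexities~\cite{BI}. In the lower bound, we compare two games on their typical transcripts, as in~\cite{Pat}.

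\section{Preliminaries}\label{sec:prelim}

We assume throughout that $k\ge2$, and identify an index $i$ with the \emph{point} $(i,f(i))$. A \emph{column} is an interval of indices, a \emph{row} is an interval of values, and a \emph{strip} is either. A \emph{cell} is the product of a column and a row.

\begin{theorem}[Marcus--Tardos~\cite{MT}]\label{thm:MT}
For every permutation $\sigma$ there is $c=c(\sigma)\ge1$ such that the following hold.
\begin{enumerate}
\item If $f$ is $\sigma$-free, then any $r$ disjoint rows and $r'$ disjoint columns form at most $c(r+r')$ cells containing a point of $f$.
\item There are at most $c^\ell$ permutations of length $\ell$ that are $\sigma$-free.
\end{enumerate}
\end{theorem}

We also use the following standard fact (see~\cite{NV}). If $f$ is $\eps$-far from avoiding a family of patterns of length at most $k$, then it has at least $\eps n/k$ disjoint copies of them. Indeed, erase a maximal disjoint collection of copies, and fill each gap by repeating an adjacent value (or by a constant, if nothing remains). This creates no copy.

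The next lemma removes ties. A copy $i_1<\dots<i_k$ is \emph{proper} if $i_a\equiv a\pmod 2$ for every $a$.

\begin{lemma}\label{lem:ties}
For every $\pi\in S_k$ there are $\pi'\in S_{2k}$ and $\sigma\in S_{3k}$ as follows. Every $f\colon[n]\to\mathbb R$ defines an injective sequence $f'$ of length $2n$ over a linearly ordered set, each entry of which is computed by one query to $f$. If $f$ is $\pi$-free, then $f'$ is $\sigma$-free and has no proper copy of $\pi'$. If $f$ is $\eps$-far from being $\pi$-free, then $f'$ has at least $\eps n/k$ disjoint proper copies of $\pi'$.
\end{lemma}

\begin{proof}
Let $f'(2i-1)=(f(i),0,i)$ and $f'(2i)=(f(i),1,i)$, ordered lexicographically. Let $\pi'(2a-1)=2\pi(a)-1$ and $\pi'(2a)=2\pi(a)$. Disjoint copies of $\pi$ give disjoint proper copies of $\pi'$. Conversely, any two odd entries of a proper copy have an even entry between them in value, so their first coordinates differ. The odd entries therefore give a copy of $\pi$ in $f$.

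Obtain $\sigma$ by replacing each entry of $\pi$ with a decreasing run of three consecutive values. Entries of $f'$ with a common first coordinate contain no decreasing triple. Hence, in a copy of $\sigma$, the top entries of the runs have distinct first coordinates and give a copy of $\pi$.
\end{proof}

\section{Hierarchies and their local computation}\label{sec:hierarchy}

In this section $f$ is injective. A \emph{grid} consists of a partition of $[n]$ into columns, a partition of the range into rows, and a set of cells called \emph{boxes}. A \emph{strip query} to a grid specifies an index or a value, and returns the strip containing it together with the boxes of that strip.

\begin{definition}[hierarchy]\label{def:hier}
A \emph{$(\Delta,Z)$-hierarchy} of depth $H$ is a sequence of successively finer grids, indexed by \emph{levels} $t=0,\dots,H$, with box sets $\calB_t$ and numbers $h_t$, satisfying the following.
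\begin{enumerate}
\item Level $0$ has one cell, which is a box. Every box of level $t+1$ lies in a box of level $t$, its \emph{parent}. At level $H$, columns are single indices and no two boxes share a strip.
\item Every strip contains at most $\Delta$ boxes of its level, and every box has at most $\Delta$ children.
\item Columns of level $t$ have length at most $h_t$. Their left endpoints lie in a known arithmetic progression of difference at least $h_t/Z$.
\item We have $h_t/Z\le h_{t+1}\le h_t$ and $\sum_t|\calB_t|h_t\le Zn$.
\end{enumerate}
A point is \emph{covered} if it lies in a box of level $H$.
\end{definition}

\begin{theorem}\label{thm:hier}
There is an absolute constant $C_0$ for which the following holds. Fix a permutation $\sigma$ and $\gamma\in(0,1)$. Let $N\ge C_1\log n$ be an integer, where $C_1=C_1(\sigma,\gamma)$, and put $\Delta=N^\gamma$ and $Z=N^{C_0}$. There is a randomized construction which, for every $f$, has the following properties with probability at least $0.99$.
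\begin{enumerate}
\item It defines a $(\Delta,Z)$-hierarchy of depth $H<N$.
\item Given its random choices, any strip query can be answered with at most $Z$ queries to $f$.
\item If $f$ is $\sigma$-free, then at most $n/N$ points are uncovered.
\end{enumerate}
\end{theorem}

We write $\poly(N)$ for $N^{O(1)}$ with an \emph{absolute} exponent. Set
\[
G=\lceil 500/\gamma\rceil,\qquad D=\lceil N^{60/G}\rceil,\qquad F=N^6,\qquad M=\lceil\log_Fn\rceil,\qquad w_s=F^{M-s}.
\]
By the choice of $C_1$, both $N$ and $D$ are large in terms of $G$ and $c=c(\sigma)$. In particular $D^4\le\Delta$ and $(GD)^{G}=\poly(N)$. The construction has three stages.

\subsection{Sampled grids}

Let $\calG_0$ be the grid with one cell, which is a box. For $s=1,\dots,M$, choose independent random sets $X_s,Y_s\subseteq[n]$. They include each index independently, with probabilities $\min(1,N/w_s)$ and $\min(1,N^6/w_s)$ respectively. A point is \emph{live} at stage $s$ if it lies in a box of $\calG_{s-1}$.

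The columns of $\calG_s$ are consecutive intervals of length $w_s$, where the last may be shorter. Its rows are obtained by cutting the rows of $\calG_{s-1}$ just above each live point of $X_s$. Its boxes are the cells containing a live point of $Y_s$.

\begin{lemma}\label{lem:sampled}
With probability at least $0.99$, the following hold for every $1\le s\le M$.
\begin{enumerate}
\item The grid $\calG_s$ has at most $U_s=N^2n/w_s$ strips. Each contains at most $w_s$ live points and at most $2N^6$ boxes.
\item Each strip of $\calG_{s-1}$ consists of at most $5N^{13}$ strips of $\calG_s$.
\item A strip query to $\calG_s$ costs $\poly(N)$ queries.
\item If $f$ is $\sigma$-free, then at most $cn/N^3$ live points lie outside the boxes of $\calG_s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expose $X_1,Y_1,X_2,Y_2,\dots$ in order. We require the following at each stage.
\begin{itemize}
\item Every column has at most $2N$ points of $X_s$ and at most $2N^6$ points of $Y_s$.
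\item Any $w_s$ live points that are consecutive in value among the live points include a point of $X_s$. Thus every row has at most $w_s$ live points.
\item Every row has at most $2N^6$ live points of $Y_s$.
\item Every cell with at least $w_s/N^5$ live points is a box.
\end{itemize}
There are $O(n)$ nontrivial conditions per stage. Given the earlier ones, each fails with probability $e^{-\Omega(N)}$ by the Chernoff bound. A union bound therefore applies.

Since $w_s<n$, there are at most $2n/w_s$ columns and at most $1+\sum_{j\le s}4Nn/w_j$ rows. This proves the first item. The live points in a row of $\calG_{s-1}$ lie in at most $2N^6F$ columns of $\calG_s$, so this row is cut at most $4N^{13}$ times. A column is cut into at most $F$ parts. This proves the second item.

Given a row of $\calG_{s-1}$ and its boxes, querying $X_s\cup Y_s$ in the columns of these boxes determines all its subrows and their boxes. Iterating from $\calG_0$ answers a row query. For a column query, we query the points of $Y_s$ in the column and find their rows. Finally, if $f$ is $\sigma$-free, then at most $cU_s$ cells are nonempty, so at most $cU_sw_s/N^5$ live points are lost.
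\end{proof}

For the rest of the section we assume the conclusions of Lemma~\ref{lem:sampled}.

\subsection{Reducing the degree}

We cannot discard all strips with more than $\Delta$ boxes, since the losses would accumulate over the levels. Instead we cut such strips, alternating between rows and columns.

\begin{lemma}\label{lem:degree}
For $1\le s<M$ there is a grid $\calG'_s$, finer than $\calG_s$ and coarser than $\calG_{s+1}$, in which every strip has at most $GD$ boxes and strip queries cost $\poly(N)$. If $f$ is $\sigma$-free, then all but $n/N^3$ of the points in boxes of $\calG_{s+1}$ lie in boxes of $\calG'_s$.
\end{lemma}

\begin{proof}
Call the strips and boxes of $\calG_{s+1}$ \emph{fine}. A \emph{band} is a union of consecutive fine strips. A row band and a column band \emph{meet} if their cell contains a fine box.

Let $\Pi_{-1}$ and $\Pi_0$ be the rows and the columns of $\calG_s$. In phase $g=1,\dots,G$ we obtain $\Pi_g$ by refining $\Pi_{g-2}$. Scan each band one fine strip at a time, accumulating a piece. As soon as the piece meets more than $gD$ bands of $\Pi_{g-1}$, we \emph{isolate} its last fine strip. This strip becomes a band, the rest of the piece becomes a band if it is nonempty, and a new piece begins. The piece left at the end also becomes a band. Isolated strips are not scanned again. Thus every non-isolated band of $\Pi_g$ meets at most $gD$ bands of $\Pi_{g-1}$.

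The strips of $\calG'_s$ are the bands of $\Pi_{G-2}$ and $\Pi_{G-1}$. Such a band is \emph{bad} if it is isolated, or if an isolation occurs in it in phase $G$. The boxes are the cells of two bands that meet and are not bad. The bound $GD$ follows.

Suppose that $f$ is $\sigma$-free, and let $a_g$ count the isolations in phase $g$. The pieces that trigger them are disjoint. Theorem~\ref{thm:MT} gives $Da_1\le c(a_1+U_s)$ and $2Da_2\le c(a_2+U_s+2a_1)$, so $a_1,a_2\le U_s$. For $g\ge3$, a triggering piece meets at most $(g-2)D$ bands of $\Pi_{g-3}$. It therefore meets more than $2D$ bands of $\Pi_{g-1}\setminus\Pi_{g-3}$, a set of size at most $3a_{g-1}$. Hence
\[
2Da_g\le c(a_g+3a_{g-1}),\qquad\text{and so}\qquad a_g\le a_{g-1}/\sqrt D.
\]
In particular $a_G\le U_s/N^{15}$. The number of points lost is at most $GU_sw_{s+1}+a_Gw_s\le n/N^3$.

It remains to bound the cost, for arbitrary $f$. Let $q_g$ be the cost of finding the band $Q\in\Pi_{g-2}$ containing a given fine strip, together with its partition in $\Pi_g$. By Lemma~\ref{lem:sampled}, $q_1,q_2=\poly(N)$. For $g\ge3$, we find $Q$ at cost $q_{g-2}$. If $Q$ is not isolated, we list its fine boxes. They lie in at most $GD$ bands of $\Pi_{g-3}$, and one recursive call for each of these bands determines how $Q$ is cut. So $q_g\le q_{g-2}+GDq_{g-1}+\poly(N)$, which gives $q_g=\poly(N)$ for all $g\le G$. A strip query needs $\poly(N)$ such calls.
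\end{proof}

\subsection{Reducing the number of children}

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
Set $\calG'_0=\calG_0$ and $\calG'_M=\calG_M$. We insert grids between $\calG'_s$, whose strips we call \emph{coarse}, and $\calG'_{s+1}$. Bands are now unions of consecutive strips of $\calG'_{s+1}$. Two bands meet if their cell contains a box of $\calG'_{s+1}$ that lies in a box of $\calG'_s$.

Start with the strips of $\calG'_{s+1}$ and perform $2G$ rounds, alternating between rows and columns. In a round, divide the current bands of each coarse strip into consecutive groups of $D$, where the last group may be smaller. Merge every group whose union meets at most $D^4$ current bands. Each round defines a grid, whose boxes are the cells of bands that meet. Merging in one direction does not increase degrees in the other, so every band meets at most $D^4$ bands at all times.

Call a coarse strip \emph{crowded} if it has more than $D$ bands at the end. We claim that none is crowded if $f$ is $\sigma$-free. Suppose that before some round every coarse strip has at most $w$ bands, where $w\ge D$. If $a$ groups in a coarse strip fail to merge, then $aD^4\le c(a+GDw)$, so $a\le w/D^2$. That strip is left with at most $w/D+1+aD\le w/\sqrt D$ bands. Initially we may take $w=D^{G/2+1}\ge(5N^{13})^2$, and the claim follows after $G$ pairs of rounds.

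Delete from the grid of the last round all boxes in crowded strips. List all the grids from coarsest to finest, and delete every box that is not contained in a box of each earlier grid. Strips now have at most $D^4$ boxes, boxes have at most $D^2$ children, and $H=M(2G+1)<N$.

Let $h_t=w_s$ from the level of $\calG'_s$ until just before that of $\calG'_{s+1}$, and let $h_H=1$. Strips of such a level are unions of strips of $\calG_{\min(s+2,M)}$. This gives the last two items of Definition~\ref{def:hier}. If $f$ is $\sigma$-free, at most $M(c+1)n/N^3\le n/N$ points are uncovered.

Finally, the rounds inside a coarse strip depend only on the coarse strips within distance $2G$ of it, in the bipartite graph whose edges are the boxes of $\calG'_s$. There are at most $(GD)^{2G+1}=\poly(N)$ of these, and each can be read at cost $\poly(N)$. Thus strip queries cost $\poly(N)$, including the check that a box lies in boxes of all earlier levels.
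\end{proof}

\section{A tester with a universal exponent}\label{sec:tester}

In this section we prove Theorem~\ref{thm:upper}. After applying Lemma~\ref{lem:ties} and renaming, we have $\pi\in S_k$, a permutation $\sigma$, an injective $f$, and $\delta=\Omega_k(\eps)$. We must distinguish two cases. In the \emph{free case}, $f$ is $\sigma$-free and has no proper copy of $\pi$. In the \emph{far case}, it has at least $\delta n$ disjoint proper copies.

Let $N=\lceil C_k\delta^{-1}\log n\rceil$ with $C_k$ sufficiently large, and fix a hierarchy as in Theorem~\ref{thm:hier} with
\[
\gamma=\frac1{(2k+4)k(k+1)}.
\]
In particular, $\Delta$ is large in terms of $k$. Let $b=\lceil N^{1/k}\rceil$, so that $H<b^k\le N^2$. We write $\rd ti$ for $t$ rounded down to a multiple of $b^i$.

\subsection{Tuples, schedules and stations}

For $S\subseteq[k]$, an \emph{$S$-tuple} of level $t$ is a family $u=(u_a)_{a\in S}$ of boxes of $\calB_t$, with repetitions allowed. Its \emph{ancestors} are obtained by taking parents coordinatewise. A tuple is \emph{below} itself and each of its ancestors. The tuple is \emph{connected} if sharing a row or a column defines a connected graph on $S$. The number of connected $S$-tuples whose $a$-th box lies in a given column is at most $k!(2k\Delta)^k\le\Delta^{k+1}$, and they can be listed with $\poly(N)$ queries.

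A tuple $u$ is \emph{realizable} if there are points $p_a\in u_a$ that are ordered, in position and in value, as the corresponding entries of $\pi$, where the index of $p_a$ has the parity of $a$. Ancestors of realizable tuples are realizable.

\begin{definition}[schedule]
A \emph{schedule} is a rooted tree $\calL$ of subsets of $[k]$, together with a \emph{scale} $j_S$ for each $S\in\calL$. The root is $[k]$, the leaves are the singletons, and the children of any other set partition it into at least two parts. We require $j_{[k]}=k$, and $0\le j_S<k$ for $S\ne[k]$.

We denote by $\calQ(S,i)$ the family of maximal sets among those $S'\in\calL$ with $S'\subsetneq S$ and $j_{S'}\ge i$.
\end{definition}

Note that $\calQ(S,0)$ consists of the children of $S$. Moreover, if $S'\in\calQ(S,i)$, then
\begin{equation}\label{eq:Q}
S'\in\calQ(S,\ell)\ \text{ for } i\le\ell\le j_{S'},
\qquad
\calQ(S',\ell)\subseteq\calQ(S,\ell)\ \text{ for }\ell>j_{S'}.
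\end{equation}
Let $K_0=O_k(1)$ be the number of schedules, and let $m_0=\delta n/(2K_0)\ge n/N$. Fix a schedule.

\begin{definition}[station]
A \emph{site} is a quadruple $(S,i,t,u)$, where $S\in\calL$, $0\le i\le j_S$, the level $t$ is a multiple of $b^i$, and $u$ is a connected $S$-tuple of level $t$. A \emph{station} $(S,i,t,u,m)$ is a site with a \emph{weight} $m$. The unique site with $i=k$ has weight $m_0$, and this station is the \emph{root}. At any other site, $m$ may be any power of two in $[h_t/(ZN^2),2h_t]$.
\end{definition}

Intuitively, a station asserts that about $m$ copies have their $S$-part in $u$, and that this part is last connected at a level in $[t,t+b^i)$. Each site has $O(\log N)\le\Delta$ possible weights. There are at most $2k(k+1)$ pairs $(S,i)$, so
\begin{equation}\label{eq:sites}
\sum_{(S,i,t,u)}h_t\le 2k(k+1)\Delta^{k+1}Zn\le NZn/4.
\end{equation}

To each station $y=(S,i,t,u,m)$ we attach random lists of stations, with the following \emph{candidates}.
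\begin{itemize}
\item If $i\ge1$, there is a list $A(y)$. Its candidates are the stations $(S,i-1,t',u',m')$ with $\rd{t'}i=t$ and $u'$ below $u$.
\item For each $S'\in\calQ(S,i)$ there is a list $T(y,S')$. Writing $j=j_{S'}$, its candidates are the stations $(S',j,t',u',m')$ with $t'>t$, $\rd{t'}{j+1}=\rd t{j+1}$, and $u'$ below $u|_{S'}$.
\end{itemize}
Each candidate enters its list with probability $\min(1,\Delta^{k+1}m'/m)$, and all these choices are independent. The \emph{rank} $\rho(y)=(k-|S|)(k+1)+k-i$ is less than $k(k+1)$. Every candidate has larger rank than $y$.

A \emph{split} of an $S$-tuple $u$ of level $t$ is a tuple $x$ of level $t+1$ below $u$ with the following property. Whenever $a,a'$ belong to different children of $S$, the boxes $x_a,x_{a'}$ lie in different rows and different columns, ordered as in $\pi$. If $x|_{S'}$ is realizable for every child $S'$, then the realizations combine, so $x$ and $u$ are realizable.

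\begin{definition}[true station]
A station $y=(S,i,t,u,m)$ is \emph{true} in exactly the following cases.
\begin{enumerate}
\item $i\ge1$, and every list of $y$ contains a true station.
\item $i=0$, $|S|\ge2$, and $u$ has a split $x$ such that for each child $S'$ of $S$, the list $T(y,S')$ contains a true station whose tuple is below $x|_{S'}$.
\item $i=0$, $|S|=1$, $t=H$, and $u$ is realizable.
\end{enumerate}
\end{definition}

\subsection{The far case}

\begin{lemma}\label{lem:complete}
Suppose that there are at least $\delta n/2$ disjoint proper copies consisting of covered points. Then for some schedule the root is true with probability at least $0.99$.
\end{lemma}

\begin{proof}
Each such copy defines a $[k]$-tuple at every level. The connected components of these tuples get finer with the level, from $[k]$ at level $0$ to singletons at level $H$, and so they form a tree $\calL$. A set $S\in\calL$ is a component on an interval of levels $[\beta_S,e_S]$, and its children appear at level $e_S+1$. Let $j_S$ be the largest $j\le k$ for which this interval contains a multiple of $b^j$. This defines a schedule. Fix a family $\calF$ of at least $m_0$ of the copies, all with the same schedule.

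For every $S$ and $i\le j_S$, a copy \emph{uses} the site $(S,i,t,u)$, where $t=\rd{e_S}i$ and $u$ is its $S$-tuple at that level. If $i\ge1$, its site for $(S,i-1)$ satisfies the conditions for the list $A$. For $S'\in\calQ(S,i)$ and $j=j_{S'}$, its site for $(S',j)$ satisfies the conditions for the list $T$. Indeed, that site has level $t'\in[\beta_{S'},e_{S'}]$, so $t'>t$. No level strictly between $t$ and $\beta_{S'}$ is a multiple of $b^i$, and no level in $[\beta_{S'},e_{S'}]$ is a multiple of $b^{j+1}$. Hence $\rd{t'}{j+1}=\rd t{j+1}$.

For each site, let $\tau\le h_t$ be the number of copies in $\calF$ using it. Discard all copies using a non-root site with $\tau<h_t/(ZN^2)$. By~\eqref{eq:sites}, this discards at most $n/(4N)\le|\calF|/4$ copies. Give each other non-root site the least power of two $m\ge\tau$ as its weight.

Let $\lambda=16k(k+1)$. As long as one of these stations, or the root, is used by at least one but fewer than $m/\lambda$ remaining copies, discard those copies. The chosen weights sum to at most $4k(k+1)|\calF|$, so this discards at most $|\calF|/4$ further copies. Call the chosen stations that are still used \emph{heavy}. The root is heavy.

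Let $y$ be heavy. If $i\ge1$, the heavy candidates for each of its lists have total weight at least $m/\lambda$. If $i=0$ and $|S|\ge2$, then at least $m/(\lambda\Delta^k)$ remaining copies using $y$ have the same $S$-tuple $x$ at level $t+1$, and $x$ is a split. For each child $S'$, the heavy candidates below $x|_{S'}$ then have total weight at least $m/(\lambda\Delta^k)$. In both cases, a list misses all of these candidates with probability at most $e^{-\Delta/\lambda}$. Heavy stations with $i=0$ and $|S|=1$ are true.

A station has at most $k+1$ lists, and the truth of its candidates is independent of these lists. By downward induction on the rank, every heavy station is false with probability $O_k(e^{-\Delta/\lambda})\le0.01$.
\end{proof}

\subsection{The free case}

Assume the free case and fix any schedule. Say that $S'\in\calQ(S,i)$ \emph{blocks} the station $y=(S,i,t,u,m)$ if $u|_{S'}$ is not realizable. The \emph{refutation} $\calR$ is the smallest set of stations that contains the root and satisfies the following for every $y\in\calR$.
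\begin{itemize}
\item If $S'$ blocks $y$, then $T(y,S')\subseteq\calR$.
\item If $y$ is not blocked and $i\ge1$, then $A(y)\subseteq\calR$.
\item If $y$ is not blocked and $i=0$, then $\calR$ contains every station in a list $T(y,S')$ whose tuple has a non-realizable ancestor at level $t+1$.
\end{itemize}
No station of $\calR$ has a realizable tuple. The tester does not know $\calR$; it is used only in the analysis.

\begin{lemma}\label{lem:invariant}
Let $(S,i,t,u,m)\in\calR$, let $i<\ell\le k$, and let $S'\in\calQ(S,\ell)$. Then the ancestor of $u|_{S'}$ at level $\rd t\ell$ is realizable.
\end{lemma}

\begin{proof}
The statement is vacuous for the root. Suppose that it holds for $y=(S,i,t,u,m)$, and that $y$ adds to $\calR$ a station $y'$ of level $t'$.

If $y'\in A(y)$, then the case $\ell=i$ holds for $y'$ because $y$ is not blocked. The cases $\ell>i$ are inherited from $y$, since $\rd{t'}\ell=\rd t\ell$. If $y'\in T(y,S')$, then for $\ell>j_{S'}\ge i$ we again have $\rd{t'}\ell=\rd t\ell$, and the statement is inherited by the second part of~\eqref{eq:Q}.
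\end{proof}

The next lemma is the reason that the exponent does not depend on $k$.

\begin{lemma}\label{lem:small}
$\Ex|\calR|\le 2N^5Z$.
\end{lemma}

\begin{proof}
Fix a non-root station $y'=(S',j,t',u',m')$. We count the stations $y=(S,i,t,u,m)$ that can add $y'$ to $\calR$, over all outcomes of the lists. If $j<j_{S'}$, then $y'\in A(y)$. This determines the site of $y$, leaving at most $\Delta$ options.

Otherwise $y'\in T(y,S')$ and $i\le j$. We claim that $y'$ and $i$ determine $\rd t{i+1}$. If $i=j$, it equals $\rd{t'}{i+1}$. If $i<j$, then $S'\in\calQ(S,i+1)$ by~\eqref{eq:Q}. By Lemma~\ref{lem:invariant}, the ancestor of $u'$ at level $\rd t{i+1}$ is realizable. By the definition of $\calR$, its ancestor at level $t+1$ is not. So the last level $t^*$ at which $u'$ has a realizable ancestor lies between $\rd t{i+1}$ and $t$. Hence $\rd t{i+1}=\rd{t^*}{i+1}$, proving the claim.

As $t$ is a multiple of $b^i$, there are at most $b$ options for it. There are also at most $k(k+1)\le\Delta$ options for $(S,i)$, at most $\Delta^{k+1}$ for $u$, and at most $\Delta$ for $m$. In total there are at most $b\Delta^{k+3}$ options for $y$.

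The event $y\in\calR$ depends only on lists of stations of smaller rank, so it is independent of the lists of $y$. Induction on the rank gives
\[
\Pr[y'\in\calR]\le b^{k-|S'|}\,\Delta^{(2k+4)\rho(y')}\,\frac{m'}{m_0}\le N^3\,\frac{m'}{m_0}.
\]
The weights at a non-root site sum to at most $4h_t$, so by~\eqref{eq:sites} all non-root weights sum to at most $NZn$. Since $m_0\ge n/N$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

To \emph{expand} a station is to generate its lists. If $i=0$, we also list the splits of its tuple or, for a singleton at level $H$, check realizability by one query.

An expansion costs $\poly(N)$ queries in expectation. Indeed, fix a list, a level $t'$ and a weight $m'$. By Definition~\ref{def:hier}, there are at most $2Zh_t/h_{t'}$ possible left endpoints for the first column of a candidate, and each belongs to at most $\Delta^{k+1}$ candidates. Toss a coin with the prescribed probability for each endpoint and each serial number up to $\Delta^{k+1}$. Only when it lands heads, look up the corresponding candidate, if there is one. Since $m'\le2h_{t'}$ and $m\ge h_t/(ZN^2)$, also for the root, the expected number of heads is $\poly(N)$. The children of a box are found by $O(Z^2)$ column queries.

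The \emph{search} for a schedule proceeds in rounds. In each round, evaluate the root under the assumption that all unexpanded stations are true. If the root is false, stop and declare the schedule \emph{refuted}. Otherwise, choose a tree that witnesses its truth: at each expanded station take one suitable member of each list, and a split if needed. This tree has $O_k(1)$ stations. Expand all its unexpanded stations.

\begin{lemma}\label{lem:search}
If the root is true, the schedule is never refuted. In the free case, it is refuted within $|\calR|+1$ rounds.
\end{lemma}

\begin{proof}
The first statement holds because the definition of truth is monotone. For the second, we show that every witness tree contains an unexpanded member of $\calR$. Its root belongs to $\calR$. Let $y\in\calR$ be an expanded station of the tree.

If $S'$ blocks $y$, then the member chosen from $T(y,S')$ is in $\calR$. If $y$ is not blocked and $i\ge1$, the member chosen from $A(y)$ is in $\calR$. Otherwise $i=0$, and $|S|\ge2$ since $u$ is not realizable. For the chosen split $x$, some $x|_{S'}$ is not realizable, and the member chosen below it is in $\calR$. Thus we can descend inside $\calR$ until we reach an unexpanded station.
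\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Make the random choices of Theorem~\ref{thm:hier}. Sample $\lceil10/\delta\rceil$ points, and reject if any is uncovered. Then run the search for each schedule for $N^6Z$ rounds, and accept if and only if all schedules are refuted. Assume that the conclusions of Theorem~\ref{thm:hier} hold.

In the free case, the first step rejects with probability $O(1/(\delta N))\le0.01$. By Lemmas~\ref{lem:small} and~\ref{lem:search} and Markov's inequality, some schedule is not refuted with probability at most $2K_0/N\le0.01$.

In the far case, if at least $\delta n/2$ points are uncovered, then the first step rejects with probability at least $0.99$. Otherwise, Lemmas~\ref{lem:complete} and~\ref{lem:search} show that the second step does.

The expected number of queries is $\poly(N)$. Stopping at $100$ times this bound adds at most $0.01$ to the error, and gives a worst-case bound of $N^C$ with $C$ absolute.
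\end{proof}

Corollary~\ref{cor:family} follows. A sequence that is $\eps$-far from avoiding $\calF$ has $\Omega_\calF(\eps n)$ disjoint copies of one member, so it suffices to test each member with reduced error probability.

\section{Hard sequences}\label{sec:hard}

In this section we construct the distributions used for Theorem~\ref{thm:lower}. The parameters are independent of those above. Fix a permutation $\sigma_0$ of length $200^2$ whose graph can be divided into $200$ rows and $200$ columns with one point in every cell. An \emph{interval} of a permutation is a set of entries that is consecutive in both position and value.

\begin{definition}[rich pattern]\label{def:rich}
A pattern $\pi\in S_k$ is \emph{rich} if, for every partition of it into intervals of size at most $\lceil k/2\rceil$, taking one entry from each part gives a pattern containing $\sigma_0$.
\end{definition}

\begin{lemma}\label{lem:rich}
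A uniformly random $\pi\in S_k$ is rich with probability $1-O(1/k)$.
\end{lemma}

\begin{proof}
The expected number of intervals of size between $3$ and $\lceil k/2\rceil$ is $\sum_\ell(k-\ell+1)^2/\binom k\ell=O(1/k)$. If there are none, every partition in question has at least $\lceil k/2\rceil$ parts. By Theorem~\ref{thm:MT}, some $\lceil k/2\rceil$ entries are $\sigma_0$-free with probability at most $(2c)^k/\lceil k/2\rceil!=O(1/k)$.
\end{proof}

\subsection{The construction}

Let $m$ be a large integer; all asymptotics are as $m\to\infty$. Set
\[
K=m^{10},\quad T=m^4,\quad \Lambda=m^{14},\quad B=m^{50},\quad R=\lceil40\log_2m\rceil,\quad \eta=\frac{\log^2m}{m}.
\]
Choose a uniformly random \emph{secret} $s\in\{0,1\}^R$.

The position of a point is a string $(a,x_1,x_2,\dots)$, where $a\in\{0,1\}$ is its \emph{side}. Its value is a string $(y_1,y_2,\dots)$ computed in steps: step $t$ reads $x_t$ and outputs $y_t$. Positions and values are ordered lexicographically. Prefixes of positions therefore define columns, and prefixes of values define rows. From now on, rows and columns are of this form. The \emph{path} of a row is the sequence of its prefixes.

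The steps are arranged as follows. There are $R$ \emph{windows} and then a final step. A window consists of an opening step, $2m$ \emph{rounds}, and a closing step. A round consists of $T$ \emph{blocks}, $\Lambda$ delay steps, and a check step. A block consists of $K$ fold steps and a decision step.

Each point carries registers $z,u,v\in\mathbb F_2$, initially zero. A step uses random data attached to the current row (for delay steps, the current column), independently for different rows and columns. We name a row after the step performed in it. The symbol $\xi$ denotes a uniform bit attached to the current row. If no range is given for $x_t$, it has only one possible value.

\begin{description}
\item[Opening] Here $x_t\in\{0,1\}$. Output $0$ and set $z=x_t$.

\item[Fold] Here $x_t\in[K]$. The row has a \emph{fold}, which is a uniform pair $(i,j)$ of distinct elements of $[K]$. If $x_t\in\{i,j\}$, the point \emph{takes the fold}: output $(i,v)$, and then set $v=\mathbf 1_{x_t=j}$. Otherwise output $(x_t,0)$.

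\item[Decision] The row is \emph{folded} if its path takes a fold in this block. A folded row has \emph{signal} $0$ or $1$ with probability $1/(2T)$ each. Any other row has signal $*$ with probability $\eta/T$. In all remaining cases the signal is blank. If the signal is a bit, output $u$ and set $u=v$; otherwise output $v$. Then set $v=0$.

\item[Delay] Here $x_t\in\mathbb Z_B$. Output $x_t+r\bmod B$, where $r$ is a uniform shift attached to the column.

\item[Check] If the path has a bit signal in this round, the \emph{verdict} is the last such bit. If it has none, but it has a $*$ and the round is \emph{armed}, then the verdict is \emph{forced}: it is $0$ in the first $m$ rounds of a window and $1$ in the last $m$. Otherwise there is no verdict. Output $\xi+u+z+ab$ if the verdict is $b$, and $\xi$ if there is none. Set $u=0$.

The first $m$ rounds of window $w$ are armed if and only if $s_w=0$. The last $m$ are armed if and only if the path has no forced verdict in the first $m$.

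\item[Closing] The \emph{class} $d$ of the window is $1$ if the path has a forced verdict in its last $m$ rounds, and $0$ otherwise. Output $\xi+z+ad$ and set $z=0$.

\item[Final] The row is \emph{good} if its path has class $s_w$ in every window $w$. In the distribution $\mathcal D_{\rm yes}$, output $\xi+a$. In $\mathcal D_{\rm no}$, output $\xi$ if the row is good and $\xi+a$ otherwise.
\end{description}

To obtain the input sequence, replace each point of side $0$ and value $y$ by the entries $(y,\pi(1)),\dots,(y,\pi(\lceil k/2\rceil))$. Replace each point of side $1$ in the same way, using the remaining entries of $\pi$. Encode all possible values as integers in a fixed order-preserving way. There are $O(m^{15}\log m)$ steps, so for fixed $k$ the length $n_m$ of the sequence satisfies
\begin{equation}\label{eq:length}
\log n_m=O(m^{15}\log^2m).
\end{equation}

\subsection{Distance and freeness}

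\begin{lemma}\label{lem:partner}
After any number of steps, each row contains at most $16$ columns. Every nonempty final row contains exactly one point of each side. In each window, the opening digits of these two points differ by the class $d$.
\end{lemma}

\begin{proof}
Every step is reversible: the side, the new row and the new registers determine the old registers. Given the old column, they also determine $x_t$. Here we use that $z=0$ before an opening step, and that $u=0$ at a check step without a verdict. By induction, a column is determined by its row, side and registers. This gives the bound $16$. In a final row all registers are zero, so there is at most one point of each side.

Given a point, we construct a point of the other side with the same path. In a window of class $d$, choose its opening digit so that $z'=z+d$. Consider a round whose verdict $b$ comes from a bit signal. At the last fold taken in the block of that signal, choose $x'_t\in\{i,j\}$ so that $v'=v+d+b$. At delay steps choose the digit that gives the same output. Copy all other digits.

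The modified register is not output at any fold or decision step. It reaches the check step as $u'=u+d+b$, and there $u'+z'+b=u+z$, as required. A forced verdict always equals $d$, and in such a round $u=u'=0$, so the outputs again agree. They agree at the closing step because $z'=z+d$.
\end{proof}

\begin{lemma}\label{lem:far}
With probability $1-o(1)$, a sequence from $\mathcal D_{\rm no}$ has at least $n_m/(2k)$ disjoint copies of $\pi$.
\end{lemma}

\begin{proof}
Fix a position. The signals on its path are independent. Each is $*$ with probability $(1-2/K)^K\eta/T$, and is non-blank with probability at most $1/T$. So each round independently has a $*$ and no bit signal with probability $\Omega(\eta)$. With probability $1-2Re^{-\Omega(\eta m)}=1-o(1)$, both halves of every window have such a round.

In that case the final row is good. Indeed, if $s_w=0$, the first half has a forced verdict and $d=0$. If $s_w=1$, the second half is armed and $d=1$. By Markov's inequality, with probability $1-o(1)$ at least half of the $n_m/k$ points of side $0$ reach good rows. Each of them has the same value as its partner from Lemma~\ref{lem:partner}, and the two yield a copy of $\pi$.
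\end{proof}

\begin{lemma}\label{lem:free}
If $\pi$ is rich, every sequence in the support of $\mathcal D_{\rm yes}$ is $\pi$-free.
\end{lemma}

\begin{proof}
Before the replacement, all points have distinct values. The points would therefore partition any copy of $\pi$ into intervals of size at most $\lceil k/2\rceil$. It suffices to show that the points contain no copy of $\sigma_0$. We use the grid argument of~\cite{GM}.

We refine the trivial partitions of the two axes, splitting one interval in two at a time, so that each interval shares points with at most $64$ intervals of the other axis. First separate the sides. Then go through the steps, treating one row at a time. In each of its at most $16$ columns, the map $x_t\mapsto y_t$ consists of at most three non-decreasing pieces; split the column into these pieces. Repeatedly split off the lowest subrow, and then split off from each piece, one by one, the subcolumns in that subrow. A position interval always meets at most two value intervals, and a value interval meets at most $48+16$ position intervals. At the end, all points are separated.

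Suppose that there is a copy of $\sigma_0$. Call the $200$ points in one of its rows or columns a \emph{line}. Consider the last moment at which some value interval contains a horizontal line or some position interval contains a vertical line. By symmetry, assume the former. The next split is on the value axis, so no position interval contains a vertical line. Each position interval thus meets at most two vertical lines. The horizontal line then meets at least $100$ position intervals, a contradiction.
\end{proof}

\section{The lower bound}\label{sec:lower}

Let $V=m^{1.9}$ and $q=V\Lambda=m^{15.9}$. We let an algorithm query points before the replacement, which only helps it. The following is our main technical lemma.

\begin{lemma}\label{lem:secret}
Consider an algorithm that queries at most $q$ points and receives their values without the final symbol. There is a single distribution which, for every $s$, is within total variation distance $o(1)$ of its transcript given $s$. The bound is uniform over algorithms and secrets.
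\end{lemma}

We may assume that the algorithm is deterministic. We first answer its queries while reading as little of the random data as possible. We then show that the signals read in this way are almost independent of the folds, and finally that they reveal almost nothing about $s$.

\subsection{Answering queries lazily}

A row is \emph{visited} once a queried point reaches it. Each fold is either \emph{hidden} or \emph{exposed}, and initially all are hidden. A fold row or decision row is \emph{$v$-lit} if its path has taken an exposed fold in the current block. A row is \emph{$u$-lit} if its path has passed, in the current round, a $v$-lit decision row with a bit signal. A row is \emph{lit} if either holds.

We follow each queried point through the steps, and keep a \emph{record} of the following operations.
\begin{enumerate}
\item[(R1)] As soon as a visited fold row is lit, expose its fold. As soon as a visited decision row is $v$-lit, read its signal. This also applies to rows visited by earlier queries.
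\item[(R2)] At a hidden fold $(i,j)$, \emph{test} whether $x_t=j$. If so, expose the fold.
\item[(R3)] At a delay step, read the shift. At a check row or closing row, read the output of its first visitor. Because of $\xi$, this is an independent uniform bit.
\item[(R4)] Suppose that the point reaches a check row that is not $u$-lit, and that this row was visited by a point with a different pair $(a,z)$. Then \emph{audit} the round: read, in order, the signals of its decision rows on this path that are not $v$-lit. We call these rows \emph{audited}.
\end{enumerate}
An audit depends only on the row at which the delay steps begin. We count it once for each such row, and no signal is read twice.

\begin{lemma}\label{lem:record}
The record and $s$ determine the answers.
\end{lemma}

\begin{proof}
A point has $v=0$ unless its row is $v$-lit, since $v$ becomes $1$ only when $x_t=j$. It follows that a point has $u=0$ unless its row is $u$-lit. So a failed test gives output $(x_t,0)$, an unlit decision row gives output $0$, and in both cases $u$ and $v$ remain zero.

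At a $v$-lit decision row the signal is known. A $u$-lit decision row that is not $v$-lit is not folded, since all folds on its path in the block are exposed. Hence its signal is not a bit. This determines all fold and decision steps, and also the verdict of a $u$-lit check row, which is never forced.

At a check row or closing row we need only the difference between the current output and that of the first visitor. At a check row that is not $u$-lit we have $u=0$, so the verdict matters only if two visitors differ in $(a,z)$. At a closing row, $d$ matters only if two visitors differ in $a$. Two such points have the same path through all earlier rounds of the window. Each of these rounds therefore ends in a $u$-lit check row or has been audited. So the record and $s$ determine which rounds are armed, which verdicts are forced, and the class.
\end{proof}

\subsection{Making the audited signals independent}

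Call the process above the \emph{real game}. We \emph{abort} it if an audited row becomes lit, or if more than $V$ audits are needed. Let $\theta=(1-1/(K-1))^K=e^{-1}+o(1)$. The \emph{ideal game} follows the same rules, except that each audited signal is replaced by an independent sample from the distribution
\[
p(0)=p(1)=\frac{1-\theta}{2T},\qquad p(*)=\frac{\theta\eta}{T},
\]
which is blank otherwise. Answers are computed from the record as in Lemma~\ref{lem:record}.

Two audited rows are in the same \emph{group} if their blocks begin at the same row. An audit adds at most one row to each group. Hence the group sizes $g$ satisfy
\begin{equation}\label{eq:groups}
g\le V,\qquad \sum g\le VT,\qquad \sum g^2\le V^2T.
\end{equation}
For an audited row $e$, let $r_e$ be the number of fold rows on its path, within its block, whose folds are exposed by the end. A record is \emph{typical} if the following hold: there is no abort; $r_e\le 2m^8$ for every audited $e$; at most $V\log m$ audited signals are non-blank; and at most one in each group is non-blank.

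\begin{lemma}\label{lem:typical}
The record of the ideal game is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
\emph{Audits.} An audit requires two distinct visited columns that stay in a common row through $\Lambda$ delay steps. Different audits give disjoint sets of such rows. At a delay step, the first visited subcolumn of a column gets a fresh uniform output. The probability that such an output ever equals an earlier output in the same row is $O(q^2m^{16}/B)=o(1)$. If this never happens, each of the rows above contains a visited column that is not the first visited subcolumn of its parent. Each query creates at most one such column. So at most $q/\Lambda=V$ audits are needed.

\emph{Tests at visited rows.} Call a test \emph{old} if its row was visited by an earlier query but its digit was not tested there before. Let $X$ be the number of successful old tests. After a failed old test, the point continues through unvisited rows only. So there are at most $q+X$ old tests.

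In the ideal game, given the record so far, $j$ is uniform among the untested digits. A test thus succeeds with probability at most $2/K$ while fewer than $K/2$ digits have been tested in its row. At most $3(q+X)/K$ rows reach $K/2$ tested digits, and each has at most one success. Hence $\Ex X\le5(q+\Ex X)/K$, and $\Ex X\le10q/K$.

\emph{Audited rows stay unlit.} On an audited path, each decision row of the round is audited or has a blank signal. So at the first moment when an audited row is lit, some audited row $e$ is $v$-lit. The responsible fold was not exposed by (R1), as then its row, and hence $e$, would have been lit earlier. It was therefore exposed by an old test. Given that a test succeeds, $i$ is uniform among $K-1$ digits, of which at most $V$ lead to audited rows in the block. The probability of this kind of abort is $O(qV/K^2)=o(1)$.

\emph{The bound on $r_e$.} Assume that there is no abort. The folds counted by $r_e$ were exposed by tests, and the path of $e$ takes none of them. At most $X$ were exposed by old tests. The others were exposed by the first visitor of their row. Call such an exposure \emph{near} if the row is among the first $m^2$ previously unvisited rows of that query, and \emph{far} otherwise. The expected number of near exposures in the whole game is at most $qm^2/K=m^{7.9}$.

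Consider two far exposures on the path of $e$, at a row $c$ and a later row $c'$. The first visitor of $c$ took its fold, whereas the first visitor of $c'$ did not. So $c$ had been visited before the query that first reached $c'$, and $c'$ comes more than $m^2$ steps after $c$. Thus at most $K/m^2=m^8$ of the exposures counted by $r_e$ are far. By Markov's inequality, with probability $1-o(1)$ we have $r_e\le2m^8$ for all $e$.

\emph{Signals.} Each audited signal is non-blank with probability at most $1/T$, independently of the past. The expected number of non-blank signals is at most $V$. Each is followed by another one in its group with probability at most $V/T$. Since $V^2/T=o(1)$, the remaining two conditions hold with probability $1-o(1)$.
\end{proof}

\begin{lemma}\label{lem:ratio}
For every $s$, the records of the real and ideal games are at total variation distance $o(1)$.
\end{lemma}

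\begin{proof}
By Lemma~\ref{lem:typical}, it suffices to show that every typical record is at least $1-o(1)$ times as likely in the real game as in the ideal one. Fix such a record. It specifies the exposed folds and excludes some values of $j$ for the hidden ones; call this event $E$. Apart from the audited signals, the record has the same probability in both games. We compare the probabilities of these signals, conditioned on $E$.

Given $E$, the hidden folds are independent. The path of an audited row $e$ takes no exposed fold in its block. At a hidden fold, its digit was tested and differs from $j$, so it equals $i$ with probability exactly $1/(K-1)$. Therefore
\begin{equation}\label{eq:folded}
\Pr[e\text{ is not folded}\mid E]=\Big(1-\frac1{K-1}\Big)^{K-r_e}=\theta+O(m^{-2}).
\end{equation}
Different groups depend on disjoint sets of folds, so they are independent given $E$. Let $\bar p\le1/T$ be the ideal probability of a non-blank signal, and consider a group of size $g$.

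Suppose first that all its signals are blank. By~\eqref{eq:folded} and a union bound, the real probability is at least $1-g\bar p-O(gm^{-2}/T)$. The ideal probability is $(1-\bar p)^g\le1-g\bar p+g^2/T^2$. The ratio is at least $1-O(gm^{-2}/T+g^2/T^2)$.

Suppose next that one signal is non-blank. By~\eqref{eq:folded}, its real probability is $1+O(m^{-2})$ times its ideal probability. Given all folds and this signal, the other signals are blank with probability at least $1-V/T$. The ratio is at least $1-O(m^{-2}+V/T)$.

Multiplying over the groups and using~\eqref{eq:groups}, the total ratio is at least
\[
1-O\big(V\log m\cdot(m^{-2}+V/T)\big)=1-o(1).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}

\begin{proof}[Proof of Lemma~\ref{lem:secret}]
By Lemmas~\ref{lem:typical} and~\ref{lem:ratio}, we may work in the ideal game. We replace its record by a \emph{display}, which determines the answers without reference to $s$.

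When a second-half round is audited, each first-half round on its path is audited or ends in a $u$-lit check row. Call the path \emph{clear} if none of the audited first-half rounds has verdict $0$. On a clear path, the second half is armed for every $s$. We display second-half audited signals on clear paths unchanged.

All other audited signals are \emph{masked}, as follows. Bits and blanks are unchanged. A $*$ is displayed as the forced verdict of its half if the round is armed and has no earlier bit signal on this path. Otherwise it is displayed as a blank. The rest of the record is displayed unchanged.

The verdict of a masked round is its last displayed bit, if any. So the display determines which paths are clear, and all the verdicts needed in Lemma~\ref{lem:record}. It remains to determine $d$ at a closing row visited from both sides. If the path is clear, $d$ is determined by the unmasked signals. If it is not clear, the two visitors had equal outputs at an audited check with verdict $0$. Both had $u=0$ there, so they have the same $z$. A forced verdict $1$ would have separated them, and hence $d=0$.

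Define a \emph{reference game} that generates a display directly and answers by these rules. It draws each masked signal from the distribution $p_0$, which gives each bit probability $(1-\theta)/(2T)$ and is blank otherwise. It draws everything else as in the ideal game. The reference game does not depend on $s$.

In the ideal game, given the display so far, the distribution of a masked signal is obtained from $p_0$ by moving probability at most $\eta/T$ from the blank to one bit. Its Kullback--Leibler divergence from $p_0$ is at most its $\chi^2$-divergence, which is $O(\eta^2/T)$. All other entries have the same conditional distributions in the two games. There are at most $VT$ masked signals, so by the chain rule the total divergence is
\[
O(V\eta^2)=O(m^{-0.1}\log^4m)=o(1).
\]
Pinsker's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Lemma~\ref{lem:rich}, it suffices to consider rich $\pi$. Take an algorithm making at most $q$ queries. In both $\mathcal D_{\rm yes}$ and $\mathcal D_{\rm no}$, the first visitor of a final row gets an independent uniform final symbol. Its partner gets the opposite symbol, except in a good row of $\mathcal D_{\rm no}$. We can therefore couple the two executions so that they agree until both points of a good row have been queried.

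By Lemma~\ref{lem:partner}, the vectors of opening digits of these two points differ by exactly $s$. The final symbols in $\mathcal D_{\rm yes}$ can be simulated from the other symbols. So Lemma~\ref{lem:secret} shows that such a pair is queried with probability at most $q^22^{-R}+o(1)=o(1)$. Thus the algorithm distinguishes the two distributions with advantage $o(1)$.

Given a large $n$, take the largest $m$ with $n_m\le n$. Repeat each entry $\lfloor n/n_m\rfloor$ times, and pad by repeating the last one. By Lemma~\ref{lem:free}, sequences from $\mathcal D_{\rm yes}$ remain $\pi$-free. By Lemma~\ref{lem:far}, with probability $1-o(1)$ a sequence from $\mathcal D_{\rm no}$ has at least $n/(4k)$ disjoint copies, and is then $\frac1{4k}$-far from being $\pi$-free. Hence every tester makes more than $m^{15.9}$ queries. Since $n<n_{m+1}$, equation~\eqref{eq:length} gives $m^{15.9}\ge(\log n)^{1.05}$ for large $n$.
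\end{proof}

\end{document}
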